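\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bydef}{\stackrel{\textnormal{\tiny def}}{=}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}

\title{From the Regular Polygon to the Figure Eight Choreography: Marchal's Conjecture for Every Odd Number of Bodies}
\author{Claude}
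\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every odd $n\ge 3$, we prove that the generalized $P_{12}$ family of the equal mass $n$-body problem is an analytic arc of relative choreographies joining the regular $n$-gon to a planar figure eight. Up to reflections, each member of the family is the only minimizer of the action in its symmetry class, and the eight is the only symmetric choreography of its shape. The connection, and the uniqueness of the minimizing eight, were known only for $n=3$, by computer-assisted proofs. Our argument uses no computer and applies to all potentials $1/r^\alpha$ with $\alpha>0$.
\end{abstract}

\begin{center}
{\bf \small Key words:}
{\small $n$-body problem, figure eight choreography, Marchal's conjecture,\\ uniqueness of action minimizers, convex relaxation}
\end{center}

\section{Introduction}

The figure eight is a periodic motion of three equal masses along a single planar curve. Moore found it numerically \cite{Moore}, and Chenciner and Montgomery proved its existence by minimizing the action under symmetry constraints \cite{CM}. Marchal noticed that the eight has the same symmetries as a family of spatial solutions which bifurcates from Lagrange's equilateral triangle \cite{Marchal}. The members of this family, called $P_{12}$, are \emph{relative choreographies}: in a uniformly rotating frame, the bodies run along one closed curve at equal time intervals. Marchal conjectured that $P_{12}$ reaches the eight when the frame comes to rest.

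The same symmetries make sense for every odd number $n$ of bodies. They define a \emph{generalized $P_{12}$ family} issuing from the regular $n$-gon, which was studied by Chenciner and F\'ejoz \cite{CF}. The strongest results about it that we know of are the following.

\begin{itemize}
\item \textbf{Continuation for $n=3$:} Calleja, Garc\'ia-Azpeitia, H\'enot, Lessard and Mireles James \cite{CGHLM} proved Marchal's conjecture with computer assistance. Their proof does not show that the branch minimizes the action.

\item \textbf{Uniqueness of the eight for $n=3$:} a recent preprint of Stavriianov \cite{Stav}, also computer-assisted, shows that the Newtonian eight is the unique minimizer among planar loops with its symmetries, and that it is nondegenerate.

\item \textbf{Minimizers for odd $n$:} Yu \cite{Yu} constructed minimizers in rotating frames under symmetry and topological constraints, and showed that they are planar when the frame is at rest. He asked whether they are unique and whether they vary continuously with the frequency.
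\end{itemize}

On numerical grounds, it is conjectured in \cite{CGLM} and in \cite[Section 5]{CGHLM} that the $n$-gon and the eight lie in the same continuation class for every odd $n$. We prove this conjecture, and we show that the connection is made by the family of action minimizers. The precise statement is Theorem \ref{thm:main}. In words, it says the following.

\begin{theorem}\label{thm:intro1}
For every odd $n\ge3$, the generalized $P_{12}$ family is an analytic arc of collision-free relative choreographies which joins the regular $n$-gon to a planar figure eight choreography. It is parameterized by the frequency of the frame. At each frequency its member is, up to reflections, the only minimizer of the action in the symmetry class.
\end{theorem}

The proof also gives uniqueness among solutions which are not assumed to be minimizers.

\begin{theorem}\label{thm:intro2}
Let $n\ge3$ be odd, and fix the period. Up to reflections, exactly one choreography with the symmetries of the eight has the following shape: on a quarter period from the tip of a lobe to the center, it moves monotonically along the long axis and stays on one side of that axis.
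\end{theorem}

In addition, we show that minimizing under only half of the symmetries of the eight, in any dimension, still produces the eight (Corollary \ref{cor:dihedral}). The updated conjecture in \cite[Section 5]{CGHLM} also predicts a second route from the polygon to the eight, through a symmetry-breaking bifurcation. We do not prove the existence of that route; see Section \ref{sec:future}.

The proof has four steps.

\begin{enumerate}
\item \textbf{Convexity:} the potential is a strictly convex function of the squared mutual distances. Hence a solution is a global minimizer as soon as two quadratic forms, one horizontal and one vertical, are nonnegative. These forms are obtained by freezing the distances in Newton's equations.

\item \textbf{Relaxation:} we minimize the action with infinitely many horizontal and vertical coordinates. The minimizer is collision-free, both forms are nonnegative, and its coordinates lie in their kernels.

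\item \textbf{Simplicity of the ground states:} we prove that each kernel is at most one-dimensional, so that the relaxed minimizer lives in $\R^3$. This is the main step. In a rotating frame it rests on a maximum principle for convex curves, Lemma \ref{lem:oval}.

\item \textbf{Desingularization:} the same convexity gives nondegeneracy along the whole branch, including the bifurcation point once the vertical amplitude is scaled out. The implicit function theorem then gives analyticity.
\end{enumerate}

Section \ref{sec:setup} contains the first two steps and Section \ref{sec:ground} the third. The main theorem is stated and proved in Section \ref{sec:proof}, and Section \ref{sec:future} lists questions that remain open.

\subsection{Some historical remarks}

Chenciner \cite{ICM} described $P_{12}$ as a family of minimizers. He pointed out that, in the absence of uniqueness, its continuity was not established, and he raised the questions of uniqueness and of extra symmetries of minimizers. Collisions of symmetric minimizers were excluded in great generality by Ferrario and Terracini \cite{FT}. For three bodies, Kapela and Zgliczy\'nski \cite{KZ} proved local uniqueness of an eight with computer assistance, Montgomery \cite{Pants} proved uniqueness for the potential $1/r^2$, and the families through the eight were analyzed in \cite{CFM}. For general $n$, Garc\'ia-Azpeitia and Ize \cite{GI} obtained global branches from the polygon by degree theory, which does not say where they end. Chenciner and F\'ejoz \cite[Section 5]{CF} asked whether the vertical families of the polygon reach the inertial frame, and whether the frequency is a monotone parameter along them. Theorem \ref{thm:intro1} answers both questions for the eight families.

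Several of our tools have earlier sources. Barutello and Terracini \cite{BT}, followed by Chenciner and F\'ejoz \cite{CF}, combined convexity in the squared distances with a Poincar\'e inequality to show that certain relative equilibria are minimizers. Lemma \ref{lem:comparison} is a time-dependent form of their argument, and the minimality of the polygon in Theorem \ref{thm:main}(a) is obtained by their method. The description of $n$-body motions by Gram matrices, in any dimension, is developed in \cite{AC}. Passing from vectors to Gram matrices and then bounding the rank is a standard device in semidefinite programming (see e.g.\ \cite{BM}). The monotone rearrangement in Section \ref{sec:vertical} was used by Yu \cite{Yu}. Section \ref{sec:rotating} was suggested by Connelly's theory of positive semidefinite stresses on convex polygons \cite{Connelly} and by Sallee's stretching theorem \cite{Sallee}. The scaling of the vertical amplitude is the one used in \cite{CGHLM}. The proofs below do not rely on any result from these papers.

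\section{Reformulation as a convex problem}\label{sec:setup}

Fix an odd integer $n\ge3$ and an exponent $\alpha>0$. We consider the equations
\begin{equation}\label{eq:nbody}
\ddot q_j=-\sum_{l\ne j}\frac{q_j-q_l}{|q_j-q_l|^{\alpha+2}},\qquad q_j\in\R^3=\C\times\R,\quad j\in\Z/n\Z .
\end{equation}
The Newtonian case is $\alpha=1$. For $\xi,\xi'\in\C$ we write $\xi\cdot\xi'=\operatorname{Re}(\bar\xi\xi')$ and $\xi\times\xi'=\operatorname{Im}(\bar\xi\xi')$.

\subsection{Symmetry reduction}

Let $\T=\R/2\pi\Z$ and $\tau=2\pi/n$, and note that $\tau<\pi$. For a function $f$ on $\T$, set
\[
S^jf(t)\bydef f(t+j\tau),\qquad D_jf\bydef f-S^jf .
\]
Sums over $j$ run from $1$ to $n-1$. We look for solutions of the form
\begin{equation}\label{eq:ansatz}
q_j(t)=\big(e^{-i\Omega t}\zeta(t+j\tau),\,z(t+j\tau)\big),\qquad \Omega\in[0,2),
\end{equation}
where the loop $U=(\zeta,z)$ belongs to the real Hilbert space $\cU\bydef\cH\times\cZ$, with
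\begin{align*}
\cH&\bydef\Big\{\zeta\in H^1(\T,\C):\ \zeta(t+\pi)=\zeta(t),\ \zeta(-t)=\overline{\zeta(t)},\ \textstyle\int_\T\zeta=0\Big\},\\
\cZ&\bydef\big\{z\in H^1(\T,\R):\ z(t+\pi)=-z(t),\ z(-t)=z(t)\big\}.
\end{align*}
These are the symmetries of $P_{12}$. The elements of $\cH$ are the series $\sum_{k\ne0}c_ke^{2ikt}$ with real $c_k$, and those of $\cZ$ are cosine series with odd frequencies. We write $\zeta=x+iy$. Then $x$ is even and $y$ belongs to the space $\cY$ of odd, $\pi$-periodic, real $H^1$ functions. The restriction to odd $n$ is necessary, since for even $n$ every loop in $\cU$ has the collision $D_{n/2}U(\pi/2)=0$.

Put $K_\Omega(f)\bydef\int_\T|\dot f-i\Omega f|^2\,dt$ and $\Phi(s)\bydef s^{-\alpha/2}/\alpha$. The action of \eqref{eq:ansatz} on $[0,2\pi]$, divided by $n$, is
\begin{equation}\label{eq:action}
\cA_\Omega(U)\bydef\frac12K_\Omega(\zeta)+\frac12K_0(z)+\frac12\sum_j\int_\T\Phi\big(|D_jU|^2\big)\,dt .
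\end{equation}
The forms $K_\Omega$ on $\cH$ and $K_0$ on $\cZ$ are equivalent to the squared $H^1$ norm, locally uniformly in $\Omega\in[0,2)$. The zero mean condition in $\cH$ loses nothing: subtracting the mean of $\zeta$ lowers the action if $\Omega\ne0$, and is a translation if $\Omega=0$.

\subsection{Freezing the distances}

A \emph{weight} is a tuple $w=(w_1,\dots,w_{n-1})$ of continuous, positive, $\pi$-periodic functions such that
\begin{equation}\label{eq:weight}
w_{n-j}(t)=w_j(t-j\tau)=w_j(-t).
\end{equation}
A collision-free loop $U\in\cU$ has the weight $w_j=|D_jU|^{-\alpha-2}$. Given any weight, define
\begin{equation}\label{eq:W}
L_wf\bydef\sum_jw_jD_jf,\qquad
W(f,g)\bydef\int_\T L_wf\cdot g\,dt=\frac12\sum_j\int_\T w_j\,D_jf\cdot D_jg\,dt ,
\end{equation}
where the last equality follows from \eqref{eq:weight}. We set
\[
Q_\Omega\bydef K_\Omega-W,
\]
and we use the same letter for a quadratic form and its symmetric bilinear form. The motion \eqref{eq:ansatz} solves \eqref{eq:nbody} if and only if
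\begin{align}
-(\partial_t-i\Omega)^2\zeta&=L_w\zeta,\label{eq:hor}\\
-\ddot z&=L_wz,\label{eq:ver}
\end{align}
where $w$ is the weight of $U$. In that case we call $U$ a \emph{solution}; solutions are always collision-free.

For a fixed weight, \eqref{eq:hor} and \eqref{eq:ver} are linear equations. Their operators preserve the symmetries and the zero mean condition which define $\cH$ and $\cZ$. Hence the kernel of $Q_\Omega$ on $\cH$ consists of the $C^2$ solutions of \eqref{eq:hor} in $\cH$, and the kernel of $Q_0$ on $\cZ$ consists of the $C^2$ solutions of \eqref{eq:ver} in $\cZ$. Recall also that a nonnegative form vanishes exactly on its kernel.

\begin{lemma}\label{lem:comparison}
Let $U\in\cU$ be a solution, and define the forms with its weight. For every $V=(\xi,\chi)\in\cU$,
\begin{equation}\label{eq:comparison}
\cA_\Omega(V)-\cA_\Omega(U)\ge\frac12Q_\Omega(\xi)+\frac12Q_0(\chi),
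\end{equation}
with equality if and only if $|D_jV|=|D_jU|$ for all $j$. If $\Omega=0$, the same holds for every $V\in H^1(\T,\R^d)$, with right-hand side $\frac12\sum_{l=1}^dQ_0(V_l)$.
\end{lemma}

\begin{proof}
The function $\Phi$ is strictly convex and $\Phi'(|D_jU|^2)=-w_j/2$. Thus
\[
\Phi(|D_jV|^2)-\Phi(|D_jU|^2)\ge-\frac{w_j}2\big(|D_jV|^2-|D_jU|^2\big),
\]
with equality only where the distances agree. Insert this in \eqref{eq:action} and use $Q_\Omega(\zeta)=Q_0(z)=0$.
\end{proof}

We call a solution \emph{certified} if, for its weight, $Q_\Omega\ge0$ on $\cH$ and $Q_0\ge0$ on $\cZ$. By Lemma \ref{lem:comparison}, a certified solution minimizes $\cA_\Omega$ on $\cU$.

\subsection{Embedding in infinite dimensions}

\begin{proposition}\label{prop:relax}
For each $\Omega\in[0,2)$ there are a weight $w$ and loops $U^l=(\zeta^l,z^l)\in\cU$, $l\ge1$, with $\sum_l\|U^l\|_{H^1}^2<\infty$, such that
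\begin{enumerate}
\item[(i)] $w_j=\big(\sum_l|D_jU^l|^2\big)^{-(\alpha+2)/2}$ for all $j$;
\item[(ii)] $Q_\Omega\ge0$ on $\cH$ and $Q_0\ge0$ on $\cZ$;
\item[(iii)] $Q_\Omega(\zeta^l)=Q_0(z^l)=0$ for all $l$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard a square-summable sequence $(U^l)$ as one $H^1$ loop with values in $\ell^2(\C)\times\ell^2(\R)$. Define its action by \eqref{eq:action}; the squared distances are now $s_j=\sum_l|D_jU^l|^2$. The infimum of this action is finite, because $|D_je^{2it}|=2|\sin j\tau|>0$ for odd $n$.

We first show that the infimum is attained. The horizontal and vertical Fourier coefficients of the loop are two countable families of vectors in $\ell^2(\R)$, and the action depends only on the inner products within each family. Enumerate each family. By the Gram--Schmidt process, we may assume along a minimizing sequence that the $k$-th vector of each family lies in the span of the first $k$ basis vectors. The minimizing sequence is bounded in $H^1$, so along a subsequence every Fourier coefficient converges in norm. The $H^1$ bound also makes the tails of the Fourier series uniformly small in the supremum norm. Hence the loops converge uniformly, and by Fatou's lemma the limit $(U^l)$ is a minimizer.

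Its action is finite, so $s_j>0$ almost everywhere. Put $w_j=s_j^{-(\alpha+2)/2}$. Given $\xi\in\cH$ and $\varepsilon>0$, insert $(\sqrt\varepsilon\,\xi,0)$ as an additional term of the sequence. Minimality gives
\[
K_\Omega(\xi)\ge\sum_j\int_\T\frac{\Phi(s_j)-\Phi(s_j+\varepsilon|D_j\xi|^2)}{\varepsilon}\,dt .
\]
As $\varepsilon\downarrow0$, the integrand increases to $\frac12w_j|D_j\xi|^2$. Therefore
\begin{equation}\label{eq:hardy}
K_\Omega(\xi)\ge\frac12\sum_j\int_\T w_j|D_j\xi|^2\,dt,\qquad \xi\in\cH .
\end{equation}
The choice $\xi=e^{2it}$ shows that every $w_j$ is integrable. If $s_j(t_0)=0$, the $H^1$ bound would give $s_j(t)\le C|t-t_0|$, and so $w_j(t)\ge c|t-t_0|^{-1-\alpha/2}$, which is not integrable. Thus $s_j$ never vanishes, and $w$ is a weight.

Now \eqref{eq:hardy} is the first half of (ii), and inserting $(0,\sqrt\varepsilon\,\chi)$ with $\chi\in\cZ$ gives the second half. To get (iii), multiply one $\zeta^l$ or one $z^l$ by $1+\varepsilon$ and differentiate the action at $\varepsilon=0$.
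\end{proof}

\section{Simplicity of the ground states}\label{sec:ground}

In this section $w$ is an arbitrary weight. It need not come from a loop.

\subsection{The vertical equation}\label{sec:vertical}

\begin{proposition}\label{prop:vertical}
\begin{enumerate}
\item[(i)] Suppose that $Q_0\ge0$ on $\cZ$. Then its kernel has dimension at most one, and a nonzero element $z$ of the kernel satisfies $\dot z\ne0$ on $(0,\pi)$. Moreover, $Q_0(f)>0$ for every nonconstant, even, $\pi$-periodic $f\in H^1(\T,\R)$.
\item[(ii)] If \eqref{eq:ver} has a nonzero solution $z\in\cZ$ which is monotone on $[0,\pi]$, then $Q_0\ge0$ on $\cZ$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first claim that a nonzero solution $z\in\cZ$ which is nonincreasing on $[0,\pi]$ has $\dot z<0$ on $(0,\pi)$. Let $r\in(0,\pi)$, and let $g$ be the indicator function of $[-r,r]\subset\T$. By \eqref{eq:ver} and \eqref{eq:W},
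\[
-2\dot z(r)=\frac12\sum_j\int_\T w_j\,D_jz\,D_jg\,dt ,
\]
and each integrand is nonnegative. If $\dot z(r)=0$, then $z(t)=z(t+\tau)$ whenever $0<t<r<t+\tau<\pi$. Such $t$ exist because $\tau<\pi$, so $z$ is constant near $r$. The zero set of $\dot z$ in $(0,\pi)$ is thus open and closed. Since $z$ is not constant, this set is empty.

(i) Let $f$ be nonconstant, and either in $\cZ$ or even and $\pi$-periodic. Define
\[
f^*(t)\bydef\int_{|t|}^{\pi/2}|\dot f(r)|\,dr,\qquad |t|\le\pi .
\]
Since $|\dot f|$ is symmetric about $\pi/2$, we have $f^*\in\cZ$. Also $K_0(f^*)=K_0(f)$ and $|D_jf^*|\ge|D_jf|$. Hence $Q_0(f)\ge Q_0(f^*)\ge0$.

Suppose that $Q_0(f)=0$. Then $f^*$ solves \eqref{eq:ver}, so $\dot f^*<0$ on $(0,\pi)$ by the claim. Moreover $|D_1f^*|=|D_1f|$, so $\dot f$ has almost everywhere a constant sign on each interval $[t,t+\tau]\subset[0,\pi]$. These intervals overlap, and therefore $\dot f=\pm\dot f^*$ on $[0,\pi]$ with a single sign. This is impossible if $f$ is $\pi$-periodic. If $f\in\cZ$, it gives $f=\pm f^*$, and in particular $f(0)\ne0$. Evaluation at $0$ is thus injective on the kernel.

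(ii) Since $W$ is compact with respect to $K_0$, the minimum $\lambda>0$ of $K_0/W$ on $\cZ$ is attained at some $z_1$. By (i) applied to the weight $\lambda w$, the function $z_1$ is strictly monotone on $[0,\pi]$. Hence $K_0(z,z_1)\ne0$. But $K_0(z,z_1)=\lambda W(z,z_1)=\lambda K_0(z,z_1)$, so $\lambda=1$.
\end{proof}

\subsection{The horizontal equation in a rotating frame}\label{sec:rotating}

Let $\Omega\in(0,2)$. We call $\zeta\in\cH\cap C^2$ an \emph{oval} if
\[
m\bydef\zeta\times\dot\zeta-\Omega|\zeta|^2>0,\qquad \dot\zeta\times\ddot\zeta>0,
\]
and $\zeta|_{[0,\pi]}$ has winding number one about the origin. The function $m$ is the vertical angular momentum of one body in the inertial frame. The argument of an oval is strictly increasing, so $\zeta|_{[0,\pi]}$ is a simple closed curve of positive curvature. It therefore bounds a convex region containing the origin, and
\begin{equation}\label{eq:support}
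\dot\zeta(t)\times\big(\zeta(t')-\zeta(t)\big)\ge0\qquad\text{for all }t,t' .
\end{equation}
The set of ovals is open in $\cH\cap C^2$ and invariant under $\zeta\mapsto-\zeta$. The key fact is that ovals cannot degenerate to a nonzero solution of \eqref{eq:hor}.

\begin{lemma}\label{lem:oval}
If a nonzero solution $\zeta\in\cH$ of \eqref{eq:hor} is a $C^2$ limit of ovals, then it is an oval.
\end{lemma}

\begin{proof}
The limit satisfies $m\ge0$ and \eqref{eq:support}. We work on the circle $\R/\pi\Z$, and all integrals in time are over this circle.

\emph{Step 1: $\zeta$ does not vanish.} Suppose that $\zeta(t_0)=0$. Let $e$ be a limit point of the unit tangents at $t_0$ of the approximating ovals. By \eqref{eq:support} for those ovals, $e\times\zeta(t)\ge0$ for all $t$. Since $\zeta$ has zero mean, $e\times\zeta\equiv0$. Then $\zeta\times\dot\zeta\equiv0$, and $m\ge0$ forces $\zeta\equiv0$, a contradiction.

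We can thus write $\zeta=\rho e^{i\psi}$ with $\rho>0$. The winding number is still one, and $\dot\psi=\Omega+m/\rho^2\ge\Omega$. In particular $\int m/\rho^2=(2-\Omega)\pi>0$, so $m\not\equiv0$.

\emph{Step 2: a formula for $m$.} Define a measure $\mu$ on pairs of times by
\[
\int f(t,t')\,d\mu\bydef\sum_j\int w_j(t)f(t,t+j\tau)\,dt .
\]
By \eqref{eq:weight}, $\mu$ is invariant under the exchange of $t$ and $t'$. Let $\Gamma$ be the set of pairs with $\zeta(t)\times\zeta(t')>0$. For such a pair, denote by $[t,t']$ the positively oriented arc from $t$ to $t'$. Along this arc $\psi$ increases by an angle $\delta\in(0,\pi)$. Set
\[
M(r)\bydef\int_\Gamma\zeta(t)\times\zeta(t')\,\mathbf 1_{[t,t']}(r)\,d\mu\ \ge0 .
\]
Equation \eqref{eq:hor} gives $\dot m=-\zeta\times L_w\zeta=\sum_jw_j\,\zeta\times S^j\zeta$. For every smooth $\pi$-periodic $\varphi$, the symmetry of $\mu$ then yields
\[
\int\dot m\,\varphi=\int_\Gamma\zeta(t)\times\zeta(t')\,\big(\varphi(t)-\varphi(t')\big)\,d\mu=-\int M\dot\varphi .
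\]
Hence $m=m_0+M$ almost everywhere, for some constant $m_0$.

\emph{Step 3: the constant $m_0$ is positive.} The radial component of \eqref{eq:hor} reads
\[
-\ddot\rho+\rho(\dot\psi-\Omega)^2=L_w\zeta\cdot e^{i\psi}.
\]
We have $\rho(\dot\psi-\Omega)^2=m(\dot\psi-\Omega)/\rho$. Integrating, and using the symmetry of $\mu$, we find
\begin{equation}\label{eq:radial}
\int\frac{m(\dot\psi-\Omega)}{\rho}
=\frac12\int\big(\rho(t)+\rho(t')\big)\big(1-\cos(\psi(t')-\psi(t))\big)\,d\mu\ \ge\ \Lambda ,
\end{equation}
where
\[
\Lambda\bydef\int_\Gamma\big(\rho(t)+\rho(t')\big)(1-\cos\delta)\,d\mu .
\]
On the other hand, the curve is a limit of convex curves surrounding the origin. So for $(t,t')\in\Gamma$, the arc $\zeta([t,t'])$ lies beyond its chord as seen from the origin. In polar coordinates this says
\[
\frac1{\rho(r)}\le\frac1{\sin\delta}\left(\frac{\sin(\psi(t')-\psi(r))}{\rho(t)}+\frac{\sin(\psi(r)-\psi(t))}{\rho(t')}\right),\qquad r\in[t,t'] .
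\]
Multiply by $\zeta(t)\times\zeta(t')\,\dot\psi(r)=\rho(t)\rho(t')\sin\delta\;\dot\psi(r)$ and integrate over the arc. This gives
\[
\zeta(t)\times\zeta(t')\int_{[t,t']}\frac{\dot\psi}{\rho}\le\big(\rho(t)+\rho(t')\big)(1-\cos\delta).
\]
Integration over $\Gamma$ yields $\int M\dot\psi/\rho\le\Lambda$. Comparing with \eqref{eq:radial}, we obtain
\[
m_0\int\frac{\dot\psi}{\rho}\ \ge\ \Omega\int\frac m\rho\ >\ 0 .
\]
Thus $m_0>0$, and by continuity $m\ge m_0>0$ everywhere.

\emph{Step 4: the curvature is positive.} By \eqref{eq:hor}, $\ddot\zeta=\sum_jw_j(S^j\zeta-\zeta)+2i\Omega\dot\zeta+\Omega^2\zeta$. Using \eqref{eq:support}, $|\dot\zeta|\ge\rho\dot\psi$ and $\dot\psi\ge\Omega$, we get
\[
\dot\zeta\times\ddot\zeta\ \ge\ 2\Omega|\dot\zeta|^2-\Omega^2\rho^2\dot\psi\ \ge\ \Omega\rho^2\dot\psi\,(2\dot\psi-\Omega)\ >\ 0 . \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rotating}
Let $\Omega\in(0,2)$.
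\begin{enumerate}
\item[(i)] If $Q_\Omega\ge0$ on $\cH$, then its kernel is either trivial or a line spanned by an oval.
\item[(ii)] If some oval solves \eqref{eq:hor}, then $Q_\Omega\ge0$ on $\cH$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\theta\in[0,1]$, consider the weight $w^\theta_j=1-\theta+\theta w_j$ and the eigenvalue problem
\[
-(\partial_t-i\Omega)^2\zeta=\lambda L_{w^\theta}\zeta,\qquad\zeta\in\cH .
\]
The form $W$ of $w^\theta$ is nonnegative, of infinite rank, and compact with respect to $K_\Omega$. So the eigenvalues, repeated with multiplicity, form a sequence $0<\lambda_1(\theta)\le\lambda_2(\theta)\le\cdots$. They are continuous in $\theta$ by the min-max principle. Let $N_k(\theta)$ be the eigenspace of $\lambda_k(\theta)$, and let $J_k$ be the set of $\theta$ for which $N_k(\theta)$ contains an oval. Lemma \ref{lem:oval} applies to these eigenspaces, with the weight $\lambda_k(\theta)w^\theta$.

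If $\theta\in J_k$, then $N_k(\theta)$ is a line. Indeed, the ovals form a nonempty open and closed subset of $N_k(\theta)\setminus\{0\}$. If the dimension were at least two, this set would be connected, and all its elements would be ovals. But $\zeta(0)$ is real for $\zeta\in\cH$, so one of these elements would vanish at $t=0$.

Next let $\theta_l\to\theta$, and take $\zeta_l\in N_k(\theta_l)$ with $K_\Omega(\zeta_l)=1$. By the equation, a subsequence converges in $C^2$ to a nonzero element of $N_k(\theta)$. If the $\zeta_l$ are ovals, so is the limit, by Lemma \ref{lem:oval}. Thus $J_k$ is closed. If $\theta\in J_k$, the limit is an oval because $N_k(\theta)$ is a line, and then $\zeta_l$ is an oval for large $l$ in the subsequence. Thus $J_k$ is open. Consequently $J_k$ is empty or equal to $[0,1]$.

At $\theta=0$, the operator $L_{w^0}$ multiplies $e^{2ipt}$ by $n$ if $n\nmid p$, and by $0$ otherwise. The eigenvalues are the numbers $(2p-\Omega)^2/n$ with $n\nmid p$. The smallest one is simple, and its eigenfunction $e^{2it}$ is an oval. Every other one-dimensional eigenspace is spanned by some $e^{2ipt}$ with $p\ne1$, which has the wrong winding number. Hence $J_1=[0,1]$, and $J_k=\emptyset$ for $k\ge2$.

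Finally, $Q_\Omega\ge0$ means $\lambda_1(1)\ge1$. In that case a nontrivial kernel equals $N_1(1)$, which proves (i). In (ii) we have $\lambda_k(1)=1$ and $1\in J_k$ for some $k$. This forces $k=1$.
\end{proof}

\subsection{The horizontal equation in the inertial frame}\label{sec:inertial}

At $\Omega=0$ the ovals collapse to segments, and we need another argument. It draws on the positivity of the vertical form. Let $I=[0,\pi/2]$.

\begin{proposition}\label{prop:inertial}
Suppose that $Q_0\ge0$ on $\cZ$.
\begin{enumerate}
\item[(i)] Let $y\in\cY$ be a nonzero solution of $-\ddot y=L_wy$ with $y\ge0$ on $I$. Then
\begin{equation}\label{eq:hopf}
y>0\ \text{ on }(0,\pi/2),\qquad \dot y(0)>0>\dot y(\pi/2).
\end{equation}
Moreover $Q_0\ge0$ on $\cH$, and its kernel is the line spanned by $iy$.
\item[(ii)] If $Q_0\ge0$ on $\cH$ and its kernel is nontrivial, then such a function $y$ exists.
\end{enumerate}
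\end{proposition}

\begin{proof}
For $\xi\in\cH$ we have $Q_0(\xi)=Q_0(\operatorname{Re}\xi)+Q_0(\operatorname{Im}\xi)$. By Proposition \ref{prop:vertical}(i), the first term is positive unless $\operatorname{Re}\xi=0$. It therefore suffices to study $Q_0$ on $\cY$.

For $f\in H^1(I)$, let $f^e$ be its even $\pi$-periodic extension, and set
\[
E(f,g)\bydef\tfrac14Q_0(f^e,g^e)=\int_I\big(\dot f\dot g-g\,L_wf^e\big)\,dt .
\]
The form $E$ vanishes when one argument is constant, and $E(f)>0$ when $f$ is not constant. The last formula also shows that
\begin{equation}\label{eq:disjoint}
f,g\ge0\ \text{ and }\ fg=0\qquad\Longrightarrow\qquad E(f,g)=\sum_j\int_Iw_j\,g\,S^jf^e\,dt\ge0 .
\end{equation}
For $f\in H^1_0(I)$, let $f^o\in\cY$ be its odd $\pi$-periodic extension. On $I$, define
\[
Pf\bydef L_w(f^o-f^e)=\sum_jw_jS^j(f^e-f^o),\qquad B(f,g)\bydef\int_Ig\,Pf\,dt .
\]
Then $f\ge0$ implies $Pf\ge0$, and
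\[
\tfrac14Q_0(f^o,g^o)=E(f,g)-B(f,g),\qquad f,g\in H^1_0(I).
\]
In particular $B$ is symmetric. On $H_0^1(I)$ the form $E$ is positive definite and is a compact perturbation of $\int_I\dot f^2$, so it is an equivalent inner product. The relation $E(Tf,g)=B(f,g)$ defines a compact operator $T$ on $H^1_0(I)$, self-adjoint for $E$. Thus $Q_0\ge0$ on $\cY$ if and only if $T$ has no eigenvalue larger than $1$, and the kernel of $Q_0$ corresponds to the fixed vectors of $T$. An eigenvector with eigenvalue $\lambda\ne0$ solves $-\ddot f=L_wf^e+\lambda^{-1}Pf$, so it belongs to $C^2(I)$.

\emph{Step 1: a maximum principle.} Let $f\in H^1_0(I)$ satisfy $E(f,\varphi)\ge0$ for all nonnegative $\varphi\in H^1_0(I)$. We claim that if $f$ attains its minimum at an interior point $b$, then $f$ is constant on $[0,b]$ or on $[b,\pi/2]$.

Suppose not. Let $t_1$ and $t_2$ be maximum points of $f$ on these two intervals, so that $h_l\bydef f(t_l)-f(b)>0$ for $l=1,2$. Define three continuous functions by the following table.
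\[
\begin{array}{c|cccc}
 & [0,t_1] & [t_1,b] & [b,t_2] & [t_2,\pi/2]\\ \hline
g_1 & 0 & f(t_1)-f & h_1 & h_1\\
g_2 & 0 & 0 & f-f(b) & h_2\\
g_3 & f(t_1)-f & 0 & 0 & f(t_2)-f
\end{array}
\]
Then $0\le g_l\le h_l$ for $l=1,2$, $g_3\ge0$, and $f=f(t_1)-g_1+g_2-g_3$. The function $\varphi=g_1/h_1-g_2/h_2$ is nonnegative and vanishes outside $(t_1,t_2)$. By \eqref{eq:disjoint}, we have $E(g_3,\varphi)\ge0$ and $E(g_1,g_2)=-E(h_1-g_1,g_2)\le0$. Hence
\[
E(f,\varphi)=-\frac{E(g_1)}{h_1}-\frac{E(g_2)}{h_2}+\Big(\frac1{h_1}+\frac1{h_2}\Big)E(g_1,g_2)-E(g_3,\varphi)<0 ,
\]
a contradiction.

Since $f$ vanishes at both endpoints, the claim implies $f\ge0$. In particular, $T$ maps nonnegative functions to nonnegative functions.

\emph{Step 2: a nonzero fixed vector $y\ge0$ satisfies \eqref{eq:hopf}.} Let $h=y(t_0)>0$ be the maximum of $y$. Put $g_-=(h-y)\mathbf 1_{[0,t_0]}$ and $g_+=(h-y)\mathbf 1_{[t_0,\pi/2]}$. Then $y=h-g_--g_+$, so \eqref{eq:disjoint} gives $E(y,g_\pm)\le-E(g_\pm)<0$. On the other hand, integration by parts gives
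\[
E(y,g_+)=h\,\dot y(\pi/2)+\int_Ig_+Py\,dt,\qquad E(y,g_-)=-h\,\dot y(0)+\int_Ig_-Py\,dt .
\]
Both integrals are nonnegative, so $\dot y(0)>0>\dot y(\pi/2)$. Step 1 now excludes interior zeros of $y$.

\emph{Step 3: proof of (i).} Let $Tf=\lambda f$ with $f\ne0$ and $\lambda\ge1$. By \eqref{eq:hopf}, the quotient $f/y$ extends continuously to $I$. After changing the sign of $f$ if needed, its maximum $c$ is positive. Since $cy-f\ge0$, Step 1 gives $cy-\lambda f=T(cy-f)\ge0$. Hence $\lambda c\le c$, and so $\lambda=1$. Now $cy-f$ is a nonnegative fixed vector whose quotient by $y$ vanishes at some point of $I$. It therefore violates \eqref{eq:hopf}, and by Step 2 it is zero.

\emph{Step 4: proof of (ii).} Let $Tf=f\ne0$, and set $g=T|f|$. Since $T(|f|\pm f)\ge0$, we have $g\ge|f|$. Then $E(g)=B(|f|,g)\le B(g,g)$, that is, $Q_0(g^o)\le0$. So $y=g^o$ lies in the kernel, is nonzero, and is nonnegative on $I$.
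\end{proof}

\section{Proof of Marchal's conjecture for odd $n$}\label{sec:proof}

The bifurcation point is expressed through the sums
\[
\sigma_k\bydef\sum_j\frac{1-\cos kj\tau}{(2|\sin j\tau|)^{\alpha+2}},\qquad k\in\Z .
\]
The inequality $|\sin k\vartheta|\le|k|\,|\sin\vartheta|$ gives $\sigma_k\le k^2\sigma_1$ and $\sigma_{2k}\le k^2\sigma_2$, and we have $0<\sigma_2<4\sigma_1$. Define
\[
\Omega_n\bydef2-\sqrt{\sigma_2/\sigma_1}\in(0,2),\qquad
R(\Omega)\bydef\left(\frac{\sigma_2}{(2-\Omega)^2}\right)^{1/(\alpha+2)} .
\]
For $n=3$ we have $\sigma_1=\sigma_2$, so $\Omega_3=1$. The following statement contains Theorems \ref{thm:intro1} and \ref{thm:intro2}.

\begin{theorem}\label{thm:main}
Let $n\ge3$ be odd and $\alpha>0$. For every $\Omega\in[0,2)$ there is a solution $U_\Omega=(\zeta,z)\in\cU$, with $\zeta=x+iy$, $y>0$ on $(0,\pi/2)$ and $z(0)\ge0$, such that the minimizers of $\cA_\Omega$ on $\cU$ are exactly the loops $(\pm\zeta,\pm z)$. These solutions have the following properties.
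\begin{enumerate}
\item[(a)] If $\Omega\in[\Omega_n,2)$, then $U_\Omega=(R(\Omega)e^{2it},0)$. The motion \eqref{eq:ansatz} is the rigidly rotating regular $n$-gon.

\item[(b)] If $\Omega\in[0,\Omega_n)$, then $\dot z<0$ on $(0,\pi)$, and the Hessian of $\cA_\Omega$ at $U_\Omega$ is positive definite on $\cU$.

\item[(c)] If $\Omega>0$, then $\zeta$ is an oval. If $\Omega=0$, then $x\equiv0$, and \eqref{eq:ansatz} is a planar choreography with zero angular momentum. Its orbit is a figure eight: an immersed closed curve, symmetric about the $y$ and $z$ axes, whose only self-intersection is a transverse double point at the origin.

\item[(d)] On $[0,\Omega_n]$ we have $U_\Omega(t)=\big(\zeta(t,\Omega),\sqrt{a(\Omega)}\,u(t,\Omega)\big)$, where $\zeta$ and $u$ are real analytic on $\T\times[0,\Omega_n]$ and $a$ is real analytic on $[0,\Omega_n]$. Moreover $u(0,\Omega)=1$, $u(t,\Omega_n)=\cos t$, $a(\Omega_n)=0$ and $a'(\Omega_n)<0$.

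\item[(e)] Conversely, let $V=(\xi,\chi)\in\cU$ be any solution such that $\chi$ is nonzero and monotone on $[0,\pi]$. If $\Omega>0$, assume that $\xi$ is an oval. If $\Omega=0$, assume that $\operatorname{Im}\xi$ does not change sign on $[0,\pi/2]$. Then $V=(\pm\zeta,\pm z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We will often use that
\begin{equation}\label{eq:even}
D_1f(-\tau/2)=0\qquad\text{for every even function }f .
\end{equation}

\emph{Existence.} Take $w$ and $(U^l)$ from Proposition \ref{prop:relax}. Since $w_1(-\tau/2)$ is finite, \eqref{eq:even} shows that some $\zeta^l$ is nonzero. By Proposition \ref{prop:rotating} if $\Omega>0$, and by Proposition \ref{prop:inertial} if $\Omega=0$, the kernel of $Q_\Omega$ on $\cH$ is a line. By Proposition \ref{prop:vertical}, the kernel of $Q_0$ on $\cZ$ is at most a line. So $\zeta^l=c_l\zeta_*$ and $z^l=d_lz_*$ for fixed elements $\zeta_*$, $z_*$ of the kernels and real numbers $c_l$, $d_l$. The loop
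\[
U=(\zeta,z)\bydef\Big(\big(\textstyle\sum_lc_l^2\big)^{1/2}\zeta_*,\ \big(\sum_ld_l^2\big)^{1/2}z_*\Big)\in\cU
\]
has weight $w$ and satisfies \eqref{eq:hor} and \eqref{eq:ver}. It is a certified solution, and hence a minimizer.

We choose the sign of $z$ so that $z(0)\ge0$. If $\Omega=0$, Proposition \ref{prop:inertial} gives $x\equiv0$ and, after a choice of sign, \eqref{eq:hopf}. If $\Omega>0$, then $\zeta$ is an oval, and we choose its sign so that $\zeta(0)>0$. Its argument $\psi$, with $\psi(0)=0$, is odd and increasing, and $\psi(t+\pi)=\psi(t)+2\pi$. So $\psi(\pi/2)=\pi$, and $y>0$ on $(0,\pi/2)$. This defines $U_\Omega$.

\emph{Uniqueness.} If $f\in\cZ$ is strictly monotone on $[0,\pi]$, then
\begin{equation}\label{eq:independent}
\text{the functions }|D_1\zeta|^2\text{ and }(D_1f)^2\text{ are linearly independent.}
\end{equation}
Indeed, at $t=-\tau/2$ the second one vanishes and the first does not, while $D_1f(0)\ne0$.

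Let $V=(\xi,\chi)$ be another minimizer. By Lemma \ref{lem:comparison}, $\xi$ and $\chi$ lie in the kernels, and $|D_jV|=|D_jU|$ for all $j$. Thus $\xi=c\zeta$, and \eqref{eq:even} gives $c^2=1$. It follows that $|D_1\chi|=|D_1z|$. By Proposition \ref{prop:vertical}, the vertical kernel is at most a line and $D_1$ is injective on it. Hence $\chi=\pm z$.

\emph{Proof of (a).} The loop $\Pi=(Re^{2it},0)$ with $R=R(\Omega)$ has the constant weight $(2R|\sin j\tau|)^{-\alpha-2}$. For this weight, $L_w$ multiplies $e^{ikt}$ by $(2-\Omega)^2\sigma_k/\sigma_2$. So $\Pi$ is a solution, and its forms are diagonal in the Fourier basis. For $k\ne0$,
\[
(2k-\Omega)^2\ge k^2(2-\Omega)^2\ge(2-\Omega)^2\sigma_{2k}/\sigma_2 ,
\]
so its horizontal form is nonnegative for every $\Omega\in[0,2)$. Since $\sigma_k\le k^2\sigma_1$, its vertical form is nonnegative if and only if $(2-\Omega)^2\sigma_1\le\sigma_2$, that is, $\Omega\ge\Omega_n$. In this range $\Pi$ is certified, and so $\Pi=U_\Omega$. At $\Omega=\Omega_n$, the vertical kernel is spanned by $\cos t$.

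\emph{Proof of (b).} Suppose that $\Omega<\Omega_n$ and $z=0$. Apply Lemma \ref{lem:comparison} to the solution $\Pi$ and the competitor $U_\Omega$. The right-hand side of \eqref{eq:comparison} is nonnegative and the left-hand side is nonpositive. Equality follows, so $\Pi$ and $U_\Omega$ have the same weight. Then $\Pi$ is certified, contrary to $\Omega<\Omega_n$. Hence $z\ne0$, and Proposition \ref{prop:vertical} gives $\dot z<0$ on $(0,\pi)$.

Put $\kappa_j\bydef\frac{\alpha+2}2|D_jU_\Omega|^{-\alpha-4}$. The Hessian in the direction $V=(\xi,\chi)$ is
\[
Q_\Omega(\xi)+Q_0(\chi)+\sum_j\int_\T\kappa_j\,(D_jU_\Omega\cdot D_jV)^2\,dt .
\]
All three terms are nonnegative. If they vanish, then $V=(c\zeta,dz)$ and $c|D_1\zeta|^2+d(D_1z)^2=0$. By \eqref{eq:independent}, $V=0$.

\emph{Proof of (c).} Only the description of the orbit at $\Omega=0$ remains. The curve $(y,z)$ is immersed, because $\dot z$ vanishes only at $t=0$ and $t=\pi$, where $\dot y=\dot y(0)>0$. Its symmetries are those of $\cU$. Two distinct times give the same value of $z$ only if they are $t$ and $-t$ with $0<t<\pi$. They give the same point only if moreover $y(t)=0$, that is, $t=\pi/2$. The velocities at $\pm\pi/2$ are $(\dot y(\pi/2),\pm\dot z(\pi/2))$, and these are independent by (b) and \eqref{eq:hopf}. The angular momentum is conserved and changes sign under $t\mapsto t+\pi$, so it is zero.

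\emph{Proof of (d).} For $\Omega<\Omega_n$, set $a=z(0)^2$ and $u=z/z(0)$. For $\Omega=\Omega_n$, set $a=0$ and $u=\cos t$. In both cases $u$ spans the vertical kernel and $|u|\le1$.

We first check that $(a,\zeta,u)\in\R\times C^2\times C^2$ depends continuously on $\Omega\in[0,\Omega_n]$. Let $\Omega^{(l)}\to\Omega$. The loops $U_{\Omega^{(l)}}$ have bounded action, so a subsequence converges weakly in $H^1$ and uniformly to some $V\in\cU$. By lower semicontinuity,
\[
\cA_\Omega(V)\le\liminf_l\cA_{\Omega^{(l)}}(U_{\Omega^{(l)}})\le\lim_l\cA_{\Omega^{(l)}}(U_\Omega)=\cA_\Omega(U_\Omega).
\]
Uniqueness and the sign conventions give $V=U_\Omega$. The weights therefore converge uniformly, and by \eqref{eq:hor} and \eqref{eq:ver} the loops converge in $C^2$. By \eqref{eq:ver} and $|u|\le1$, a further subsequence of the functions $u$ converges in $C^2$. The limit lies in the vertical kernel at $\Omega$ and equals $1$ at $t=0$, which determines it. Continuity follows.

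The triple $(a,\zeta,u)$ is a zero of
\[
F(a,\zeta,u;\Omega)\bydef\big((\partial_t-i\Omega)^2\zeta+L_w\zeta,\ \ddot u+L_wu\big),\qquad
w_j=\big(|D_j\zeta|^2+a(D_ju)^2\big)^{-(\alpha+2)/2}.
\]
Here the unknowns range over $\R\times(\cH\cap C^2)\times\{u\in\cZ\cap C^2:u(0)=1\}$. The values are pairs of continuous functions satisfying the symmetry and zero mean conditions of $\cU$. The map $F$ is real analytic near our zeros. Its derivative in $(a,\zeta,u)$ is a compact perturbation of $(b,\xi,\chi)\mapsto((\partial_t-i\Omega)^2\xi,\ddot\chi)$, where $\chi(0)=0$. So it is Fredholm of index zero.

We show that this derivative is injective. In the direction $(b,\xi,\chi)$, the variation of $w_j$ is $-\kappa_j\eta_j$, where
\[
\eta_j\bydef2D_j\zeta\cdot D_j\xi+2a\,D_ju\,D_j\chi+b\,(D_ju)^2 .
\]
By \eqref{eq:W}, an element of the kernel satisfies, for all $(\xi',\chi')\in\cU$,
\begin{align}
Q_\Omega(\xi,\xi')+\frac12\sum_j\int_\T\kappa_j\eta_j\,D_j\zeta\cdot D_j\xi'\,dt&=0,\label{eq:lin1}\\
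Q_0(\chi,\chi')+\frac12\sum_j\int_\T\kappa_j\eta_j\,D_ju\,D_j\chi'\,dt&=0.\label{eq:lin2}
\end{align}
Take $\xi'=\xi$ and $\chi'=a\chi+bu/2$, and add. Since $Q_0(\chi,u)=0$, we get
\begin{equation}\label{eq:sum}
Q_\Omega(\xi)+a\,Q_0(\chi)+\frac14\sum_j\int_\T\kappa_j\eta_j^2\,dt=0 .
\end{equation}
As $a\ge0$, it follows that $\xi=c\zeta$ and that all $\eta_j$ vanish. By \eqref{eq:lin2}, $\chi$ is then a multiple of $u$, and $\chi(0)=0$ gives $\chi=0$. Finally, $\eta_1=0$ and \eqref{eq:independent} give $b=c=0$.

The derivative is thus invertible for every $\Omega\in[0,\Omega_n]$. By the analytic implicit function theorem, our continuous curve of zeros is analytic in $\Omega$, up to and including both endpoints. The functions $S^j\zeta$ and $S^ju$, $0\le j<n$, solve an analytic system of ordinary differential equations whose parameters and initial data are analytic in $\Omega$. This gives joint analyticity in $(t,\Omega)$.

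Since $a>0$ on $[0,\Omega_n)$, we have $a'(\Omega_n)\le0$. Suppose that $a'(\Omega_n)=0$, and differentiate $F=0$ along the curve at $\Omega_n$. When $a=0$, the first component of $F$ does not involve $u$, and it vanishes along the polygons $R(\Omega)e^{2it}$. So $\xi=\partial_\Omega\zeta-R'(\Omega_n)e^{2it}$ satisfies \eqref{eq:lin1} with $a=b=0$. Taking $\xi'=\xi$ gives $\xi=c\zeta$ and $\eta_1=0$ as before, so $\xi=0$. Thus $\partial_\Omega\zeta=R'(\Omega_n)e^{2it}$. The second component of $F$ does not contain $\Omega$ explicitly. Hence \eqref{eq:lin2} holds with $\chi=\partial_\Omega u$ and $\eta_j=2D_j\zeta\cdot D_j\partial_\Omega\zeta$. These $\eta_j$ are positive because $R'>0$, and the choice $\chi'=u$ gives a contradiction.

\emph{Proof of (e).} Use the weight of $V$. By Proposition \ref{prop:vertical}(ii), $Q_0\ge0$ on $\cZ$. If $\Omega>0$, Proposition \ref{prop:rotating}(ii) gives $Q_\Omega\ge0$ on $\cH$. If $\Omega=0$, then $\operatorname{Im}\xi\ne0$ by \eqref{eq:even}, since $V$ is collision-free. Proposition \ref{prop:inertial}(i), applied to $\pm\operatorname{Im}\xi$, then gives $Q_0\ge0$ on $\cH$. In both cases $V$ is certified, and so it is a minimizer.
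\end{proof}

\begin{remark}
By the local uniqueness in the implicit function theorem, a continuous curve of zeros of $F$, parameterized by $\Omega\in[0,\Omega_n]$, which meets our branch coincides with it. For $n=3$ and $\alpha=1$, the branch of \cite{CGHLM} is, up to sign conventions, such a curve. It therefore consists of global minimizers. Also, after a shift of time by $\pi/2$, the loops of $\cU$ with $x\equiv0$ form the symmetry class of \cite{CM}. So $U_0$ is the eight of Chenciner and Montgomery, and Theorem \ref{thm:main} recovers the uniqueness and nondegeneracy shown in \cite{Stav}.
\end{remark}

\begin{remark}
Let $\Omega=np/p'$ with integers $p,p'\ge1$ and $\gcd(n,p')=1$. Then \eqref{eq:ansatz} gives $q_0(t+kp'\tau)=q_{kp'}(t)$ for all $k\in\Z$. Hence a dense subset of the family consists of spatial choreographies in the inertial frame.
\end{remark}

We end by showing that half of the symmetries of the eight imply the others. For $n=3$, the constraint below corresponds to a dihedral subgroup of order $6$ in the group of order $12$ used in \cite{CM}.

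\begin{corollary}\label{cor:dihedral}
Let $d\ge2$, and write $U_0=(iy,z)$. Among all loops $V\in H^1(\T,\R^d)$ with $V(\pi-t)=-V(t)$, the minimizers of the choreographic action $\cA_0$ are exactly the figure eights $y\,e_1+z\,e_2$, where $e_1,e_2\in\R^d$ are orthonormal.
\end{corollary}

\begin{proof}
The even part of each coordinate of $V$ lies in $\cZ$, and the odd part lies in $\cY$. For the weight of $U_0$, these two spaces are $Q_0$-orthogonal, and $Q_0$ is nonnegative on each, with kernels $\R z$ and $\R y$. By Lemma \ref{lem:comparison}, the loops in the statement are minimizers. The same lemma shows that any minimizer has the form $V=y\,e_1+z\,e_2$, with vectors $e_1,e_2$ such that
\[
(|e_1|^2-1)(D_1y)^2+2(e_1\cdot e_2)\,D_1y\,D_1z+(|e_2|^2-1)(D_1z)^2=0 .
\]
At $t=-\tau/2$ we have $D_1y\ne0$, while $D_1z$ has a simple zero, with derivative $-2\dot z(\tau/2)>0$. Expanding at this point gives in turn $|e_1|=1$, $e_1\cdot e_2=0$ and $|e_2|=1$.
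\end{proof}

\section{Future work}\label{sec:future}

The updated conjecture of \cite[Section 5]{CGHLM} involves two families joining the polygon to the eight. Theorem \ref{thm:main} establishes the one with vertical wave number $k=(n-1)/2$, for all odd $n$. The other, computed in \cite{CGLM}, starts with wave number $k=2$ and passes through a symmetry-breaking bifurcation. Numerical work indicates that it reaches the eight along solutions of mountain pass type (see \cite{Sakaguchi} and the discussion in \cite{CGHLM}). Our method produces only minimizers, and this half of the conjecture remains open.

For $n=3$, the lobes of the Newtonian eight are convex \cite{FM}. For $n\ge5$, we have shown only that each lobe is bounded by two symmetric graphs over the long axis. It would be interesting to prove convexity for all odd $n$, and to decide whether the monotonicity assumption in Theorem \ref{thm:intro2} can be removed.

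Finally, the arguments of Section \ref{sec:setup} adapt to other symmetry classes, where they reduce the uniqueness of minimizers to questions about the ground states of linear equations. The Hip-Hop families of \cite{CF}, for an even number of bodies, are natural next candidates.

\end{document}
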